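\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\title{Adaptive minimax rates for heterogeneous treatment effect estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimax theory for the conditional average treatment effect (CATE) under rough confounding assumes a H\"older effect and known smoothness indices. We remove each of these restrictions, for a known covariate density. First, for every $1\le p\le\infty$, we characterize the convergence exponents that a single estimator can attain in $L_p$ across any range of effect and nuisance smoothness levels. Adaptation over the whole H\"older scale is possible if and only if $p\le4$, and it then costs only a constant factor. For $p>4$, and under uniform or pointwise loss, it costs a power of the sample size. Second, we show that with nuisance smoothness $s$, the information separating two effects with a smooth difference $\Delta$ is of order $\int\min\{n\Delta^2,n^2|\Delta|^{2+d/(2s)}\}$. Under this loss, local entropy determines the minimax risk over general convex classes of effects. We also obtain an $L_2$ oracle inequality for arbitrary classes that requires no knowledge of the nuisance smoothness. The lower bounds use multiscale fuzzy hypotheses, and the upper bounds use tests built from pairs of nearby observations.
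\end{abstract}

\section{Introduction}

Knowing who benefits from a treatment is often as useful as knowing whether it helps on average. In observational data, variation in the effect has to be separated from variation in the confounding, and an analyst seldom knows how regular either one is. This paper determines what that ignorance costs.

We observe $n$ independent copies of $Z=(X,A,Y)$, where $X\in[0,1]^d$ has density $f$, $A\in\{0,1\}$ is the treatment, and $Y\in[0,1]$ is the outcome. Write
\[
\pi(x)=\Pr(A=1\mid X=x),\qquad \mu_a(x)=\E(Y\mid X=x,A=a),\qquad \tau=\mu_1-\mu_0 .
\]
Under consistency, ignorability and overlap, $\tau$ is the conditional average treatment effect (CATE).

Suppose that $\pi$, $\mu_0$ and $\tau$ have H\"older smoothness $\alpha$, $\beta$ and $\gamma$, and put $s=(\alpha+\beta)/2$. When $f$ is known or accurately estimable, Kennedy et al.\ \cite{KBRW} found the pointwise minimax rate $n^{-\rho(s,\gamma)}$, where
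\[
\rho(s,\gamma)=\min\Big\{\frac{\gamma}{2\gamma+d},\ \frac1{1+d/(4s)+d/(2\gamma)}\Big\}.
\]
Liu and Neykov \cite{LN}, whose work is our starting point, proved that the same exponent governs the $L_2$ and $L_\infty$ risks. Both lower bounds use covariate supports that change with $n$. Hou and Li \cite{HL} obtained the pointwise bound for the uniform density, and showed that an unknown rough density can lower the exponent.

The estimators in these papers have two resolutions, one for the effect and one for the nuisance functions, and both are set using $(s,\gamma)$. Orthogonal learners and the associated selection rules allow general classes of effects \cite{NW,FS,K23,LS}, but their guarantees contain the errors of first-stage nuisance estimates and do not reach the exponent $\rho$ when those functions are rough. The structure-adaptive method of \cite{Kim} requires the outcome regressions to lie in a reproducing kernel Hilbert space. Two questions therefore remain. Can the minimax rate be attained without knowing the smoothness? And what replaces it when the effect has a structure other than H\"older smoothness?

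Experience suggests that adaptation should cost at most a logarithm, as it does for regression at a point \cite{Lep,BL} and for averaged treatment effects \cite{LMRT}. For the CATE the answer depends on the loss. Suppose we ask one estimator for $L_p$ error $n^{-a(\theta)+o(1)}$ on each class $\theta=(s,\gamma)$ in a set $\Theta$. Our main result, Theorem~\ref{thm:main}, states that this is possible if and only if, for all $\theta=(s,\gamma)$ and $\theta'=(s',\gamma')$ in $\Theta$,
\begin{align}
a(\theta)&\le\rho(s,\gamma),\label{C1}\\
\min\{a(\theta),a(\theta')\}&\le\Big(1+\frac d{p\gamma}\Big)\rho(s',\gamma).\label{C2}
\end{align}
The choice $a=\rho$ satisfies these conditions for every $\Theta$ exactly when $p\le4$. In that range a single estimator is minimax up to constants for all $(\alpha,\beta,\gamma)$ in any given compact range. Thus the $L_2$ rate of \cite{LN} needs no knowledge of the smoothness. In contrast, the $L_\infty$ rate of \cite{LN} and the pointwise rate of \cite{KBRW} cannot be attained adaptively, even up to a factor $n^{o(1)}$.

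The explanation of this threshold also answers the second question. Put
\begin{equation}\label{eq:phi}
\sigma=2s,\qquad p_s=2+\frac d{\sigma},\qquad \phi(u)=\min\{nu^2,n^2u^{p_s}\},\qquad I(g)=\int\phi(|g|).
\end{equation}
We show that $I(\tau-\tau')$ plays the role that $n\|\tau-\tau'\|_2^2$ plays in regression. Small differences between effects are therefore measured by the data in $L_{p_s}$, and $p_s>4$ whenever the nuisance functions affect the rate. Losses stronger than $L_{p_s}$ penalize narrow bumps that cannot be attributed either to the effect or to confounding. Under the loss $I$, we determine the minimax risk of general convex classes of effects from their local entropy. Under $L_2$ loss, the classical equation $H(r)\asymp nr^2$ for a class with entropy $H$ becomes $H(r)\asymp\phi(r)$.

Several of our tools have earlier sources. Hiding an effect in the product of two nuisance perturbations comes from \cite{R09,KBRW}, and comparing many such mixtures with one baseline comes from \cite{LN}. Squared partitions of unity and the splitting of a sample into connected components are used in \cite{AP}. Our local scale function follows the decomposition of \cite{FP}. Comparisons between classes are known to govern adaptation for linear functionals \cite{CL}. Close pairs and second-order corrections appear in \cite{R08,GH}. Estimation by tests and local entropy is due to Le Cam and Birg\'e \cite{LC,Bir}; see \cite{Ney} for convex sets. Section~\ref{sec:lower} gives the lower bounds and Section~\ref{sec:upper} the estimators.

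Throughout, integrals and $L_p$ norms are taken with respect to Lebesgue measure on $[0,1]^d$. We write $|E|$ for the measure of a set, $\av_Eg$ for the average of $g$ on $E$, and $|x|$ for the maximum norm of a point. The ball $\cH^\gamma(L)$ consists of functions whose derivatives of order at most $j=\lceil\gamma\rceil-1$ are bounded by $L$, and whose derivatives of order $j$ are $(\gamma-j)$-H\"older with constant $L$. Thus $\cH^\gamma(L)\subset\cH^{\gamma'}(dL)$ for $\gamma'\le\gamma$. Constants $c,C$ and those implicit in $\lesssim,\gtrsim,\asymp$ do not depend on $n$ or on the distribution, and $n$ is sufficiently large. We write $\ell=\log n$ and often use
\begin{equation}\label{eq:scale}
c^{p_s}\phi(u)\le\phi(cu)\le c^2\phi(u)\quad(0<c\le1),\qquad r^{d/\gamma}\phi(r)=1\quad\text{for }r=n^{-\rho(s,\gamma)}.
\end{equation}

\section{Lower Bound}\label{sec:lower}

Fix $L\ge1$, $\epsilon_0\in(0,1/4]$, and any known density $f$ with $0<f_-\le f\le f_+<\infty$ on $[0,1]^d$. All smoothness indices lie in an arbitrary fixed interval $[m_0,m]$, where $m_0>0$ and $m$ is an integer. For a class of functions $\cT$, let $\cP(\alpha,\beta,\cT)$ be the set of distributions such that:
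\begin{itemize}
\item[1.] $X$ has density $f$, and $\epsilon_0\le\pi\le1-\epsilon_0$.
\item[2.] $\pi\in\cH^\alpha(L)$, $\mu_0\in\cH^\beta(L)$, and $\tau\in\cT$.
\end{itemize}
For $\theta=(s,\gamma)$, let $\cP_\theta$ be the union of $\cP(\alpha,\beta,\cH^\gamma(L))$ over $\alpha,\beta\in[m_0,m]$ with $\alpha+\beta=2s$. Given $\Theta\subset[m_0,m]^2$, call $a:\Theta\to[0,\infty)$ \emph{attainable in $L_p$} if one sequence of estimators satisfies
\[
\sup_{P\in\cP_\theta}\E_P\|\hat\tau-\tau\|_p^2\le n^{-2a(\theta)+o(1)}\qquad\text{for every }\theta\in\Theta .
\]

\begin{theorem}\label{thm:lower}
Let $1\le p\le\infty$.
\begin{itemize}
\item[(1.)] For all $\alpha,\beta,\gamma$,
\[
\inf_{\hat\tau}\sup_{P\in\cP(\alpha,\beta,\cH^\gamma(L))}\E_P\|\hat\tau-\tau\|_p^2\gtrsim n^{-2\rho(s,\gamma)} .
\]
\item[(2.)] For all $s',\gamma$ there is a distribution $P_0$, depending on $n$, with $\pi=\mu_0=1/2$ and effect $\tau_0\in\cH^\gamma(L)$, such that every estimator satisfies
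\[
\E_{P_0}\|\hat\tau-\tau_0\|_p^2+\sup_{P\in\cP(s',s',\{0\})}\E_P\|\hat\tau\|_p^2\gtrsim n^{-2(1+d/(p\gamma))\rho(s',\gamma)} .
\]
The bound for $p=\infty$ also holds for the error at any fixed point.
\end{itemize}
Consequently, every attainable $a$ satisfies \eqref{C1} and \eqref{C2}.
\end{theorem}

Part (2.) compares a completely randomized experiment with observational studies in which the treatment does nothing. Under uniform loss, these two situations together are as hard as the model in which both the effect and the nuisance functions are rough.

For general classes, call $(\alpha,\beta,\cT)$ \emph{regular} if $\cT$ is a convex subset of $\cH^{\sigma}(L_0)$ for some $L_0\ge1$, its members are bounded by $1/4$ in absolute value, and either $\alpha=\beta$ or $\min(\alpha,\beta)$ is not an integer. The smoothness requirement mirrors the H\"older case, where the nuisance functions affect the rate only if $\gamma>\sigma$. Indeed,
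\begin{equation}\label{eq:low}
\rho(s,\gamma)<\gamma/(2\gamma+d)\iff d/\sigma>2+d/\gamma .
\end{equation}
Since $\phi^{1/p_s}$ is increasing and concave, $d_n(t,t')=I(t-t')^{1/p_s}$ is a metric. Fix $K\ge2$. Let $M(r)$ be the largest size of a subset of $\cT$ with pairwise $d_n$-distances at least $r$ that lies in a closed ball of radius $Kr$ centered in $\cT$. Define
\[
\cE_n(\cT)=\sup\{r^{p_s}: r>0,\ \log M(r)\ge r^{p_s}\},\qquad\sup\emptyset=0 .
\]

\begin{theorem}\label{thm:lowerconvex}
If $(\alpha,\beta,\cT)$ is regular, then $\inf_{\hat\tau}\sup_{P\in\cP(\alpha,\beta,\cT)}\E_PI(\hat\tau-\tau)\gtrsim\cE_n(\cT)$.
\end{theorem}

\subsection{Lower bounds based on multiscale fuzzy hypotheses}

Earlier constructions hide bumps of a prescribed height, using nuisance perturbations of one width. A general class offers no choice of shape. The next theorem hides an arbitrary smooth function, by letting the width of the perturbations follow its local size.

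\begin{theorem}\label{thm:fuzzy}
There are $c_0\in(0,1)$ and $C_0$, depending only on $(\alpha,\beta,d,f_+)$, with the following property. Let $\|\tau_0\|_\infty\le1/4$, $\varepsilon\in(0,1]$ and $\mathcal D\subset\cH^\sigma(1)$. Assume that $\alpha=\beta$, or that $\min(\alpha,\beta)$ is not an integer, or that $\|\Delta\|_\infty\le\varepsilon$ for all $\Delta\in\mathcal D$. Then there are a law $\bar P$ of the sample and, for each $\Delta\in\mathcal D$, a mixture $\bar Q_\Delta$ of laws $P^n$ with $P\in\cP(\alpha,\beta,\{\tau_0+c_0\Delta\})$, such that
\[
\KL(\bar Q_\Delta,\bar P)\le C_0\{I(\Delta)+\phi(\varepsilon)\}.
\]
If $\alpha=\beta$, then $\bar P=P_0^n$, where $P_0$ has $\pi=\mu_0=1/2$ and effect $\tau_0$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:fuzzy}.
\end{proof}

\subsection{Minimax and adaptive lower bounds}

We use Fano's inequality in the following form \cite[Chapter 2]{Tsy}. If $M\ge2$ laws each have divergence at most $(\log M)/100$ from one reference law, then every test errs with probability at least $1/4$ under one of them. For $M=2$ this follows from Pinsker's inequality. The effect is constant within each of our mixtures, so separation of the effects turns this into a risk bound.

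\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $B_0$ be smooth and supported in $(-1/2,1/2)^d$, with $0\le B_0\le B_0(0)=1$. Let $c$ be a small constant.

(1.) Put $r=n^{-\rho(s,\gamma)}$, and split $[0,1]^d$ into cubes of side $h\asymp r^{1/\gamma}$ with centers $x_j$. The Varshamov--Gilbert bound gives $M$ functions
\[
\Delta_w=cr\sum_jw_jB_0((\cdot-x_j)/h),\qquad w_j\in\{0,1\},
\]
with pairwise $L_1$ distances $\gtrsim cr$ and $\log M\gtrsim h^{-d}\asymp\phi(r)$. They lie in $\cH^\gamma(1/d)$. If $\rho(s,\gamma)<\gamma/(2\gamma+d)$, they lie in $\cH^\sigma(1)$ by \eqref{eq:low}. Theorem~\ref{thm:fuzzy} with $\tau_0=0$ and $\varepsilon=cr$ then gives divergences at most $2C_0c^2\phi(r)$. Otherwise $\phi(r)=nr^2$. The binary-outcome laws with $\pi=\mu_0=1/2$ and $\tau=c_0\Delta_w$ then have $n$-sample divergence $\lesssim c^2\phi(r)$ from the one with $\tau=0$. Fano's inequality applies in both cases.

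(2.) Use $\phi$ with $s=s'$. Put $r=n^{-\rho(s',\gamma)}$, $h=r^{1/\gamma}$, $\Delta=-crB_0((\cdot-x_0)/h)$ and $\tau_0=-c_0\Delta$. Then $I(\Delta)\le c^2h^d\phi(r)=c^2$. If $\rho(s',\gamma)<\gamma/(2\gamma+d)$, apply Theorem~\ref{thm:fuzzy} with $\alpha=\beta=s'$ and $\varepsilon=1/n$. It gives a mixture over $\cP(s',s',\{0\})$ with divergence $\lesssim c^2+1/n$ from $P_0^n$. Otherwise the law with $\pi=\mu_0=1/2$ and $\tau=0$ has divergence $\lesssim c^2nr^2h^d=c^2$. Finally, $\|\tau_0\|_p\asymp r^{1+d/(p\gamma)}$ and $\tau_0(x_0)\asymp r$.

The last assertion follows because $P_0\in\cP_{(s,\gamma)}$ for every $s$, and $\cP(s',s',\{0\})\subset\cP_{(s',\gamma')}$ for every $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lowerconvex}]
Suppose $\cE_n(\cT)>0$, and choose $r$ with $\log M(r)\ge r^{p_s}\ge\cE_n(\cT)/2$. Let $t_1,\dots,t_{M(r)}$ be a corresponding packing with center $\tau_0$, and set $\Delta_j=c(t_j-\tau_0)/(2L_0)$. By convexity, $\tau_0+c_0\Delta_j\in\cT$. By \eqref{eq:scale}, these effects have $d_n$-separation at least $c_0cr/(2L_0)$, and $I(\Delta_j)\le c^2(Kr)^{p_s}$. For small $c$ and $\varepsilon$, Theorem~\ref{thm:fuzzy} bounds the divergences by $r^{p_s}/100$. Fano's inequality completes the proof.
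\end{proof}

\section{Upper Bound}\label{sec:upper}

Our estimators compare candidate effects two at a time. The distance between two candidates is known, so we can compute how many pairs of observations are needed to tell them apart. We then use the finest partition that supplies that many pairs. This makes the confounding bias as small as the comparison allows, without estimating the nuisance smoothness.

\subsection{Proposed score and decomposition}

We first simplify the design. Draw a Poisson variable with mean $n/2$ and use that many observations. If it exceeds $n$, an event of probability at most $e^{-cn}$, return a fixed candidate; this affects none of the bounds below. Keep each observation with probability $f_-/f(X)$, and assign it to one of two halves by a fair coin. We may thus work with two independent Poisson samples of mean size $f_-n/4$, with uniform covariates and the original law of $(A,Y)$ given $X$. For $L_p$ risks, averaging over the auxiliary randomness gives a nonrandomized estimator with no larger risk.

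Consider one half-sample and a finite partition into dyadic cubes $Q$ of side at most $n^{-1/d}$. For $x\in Q$, let $\delta(x)$ be the side of $Q$, and put
\[
\omega(x)=|Q|^{-1}\Pr(Q\text{ contains at least two observations})\asymp n^2\delta(x)^d,\qquad\|g\|_\omega^2=\int\omega g^2 .
\]
Let $\Pi$ be the orthogonal projection onto functions that are polynomials of degree at most $m$ on each cube. On $Q$ it has the form $\Pi g(x)=\av_Q\{\Pi_Q(x,\cdot)g\}$, where the kernel $\Pi_Q$ is symmetric and bounded by a constant depending on $(d,m)$.

In each cube with at least two observations, choose an ordered pair $(Z,Z')$ at random. For functions $g$ and $t$, write $Y_t=Y-At(X)$ and $Y_t'=Y'-A't(X')$, and define
\[
\Xi_Q=g(X)\big\{AY_t-\Pi_Q(X,X')(A'Y_t+AY_t')\big\}+AY_t'\,\av_Q\{g\,\Pi_Q(\cdot,X)\Pi_Q(\cdot,X')\}.
\]
The \emph{score} $S(g,t)$ is the sum of $\Xi_Q$ over these cubes. It is linear in $g$ and affine in $t$.

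\begin{proposition}\label{prop:score}
Let $g$ be bounded, let $\|t\|_\infty\lesssim1$, and put $v=\pi(1-\pi)$. Then
\[
\E S(g,t)=\int\omega g\{v(\tau-t)+b_1+b_2\},
\]
where $|b_1|\lesssim\delta^\sigma$ and $|b_2|\lesssim n^{-m_0/d}(|\tau-t|+\av_Q|\tau-t|)$ on each $Q$. Moreover, for $y>0$,
\[
\Pr\{|S(g,t)-\E S(g,t)|\ge y\}\le2\exp\Big(-\frac{cy^2}{\|g\|_\omega^2+\|g\|_\infty y}\Big).
\]
\end{proposition}
\begin{proof}
Let $\bar y=\E(Y_t\mid X)=\mu_0+\pi(\tau-t)$. Then $\E(AY_t\mid X)=\pi\bar y+v(\tau-t)$. Given that $Q$ contains a pair, its two members are independent with covariates uniform on $Q$. The conditional mean of $\Xi_Q$ is therefore
\[
\av_Q\big[g\{v(\tau-t)+(\pi-\Pi\pi)(\bar y-\Pi\bar y)\}\big].
\]
Taylor's theorem gives $|\pi-\Pi\pi|\lesssim\delta^\alpha\le n^{-m_0/d}$ and $|\mu_0-\Pi\mu_0|\lesssim\delta^\beta$. The two summands of $\bar y$ produce $b_1$ and $b_2$. Contributions from different cubes are independent, and $|\Xi_Q|\lesssim|g(X)|+\av_Q|g|$. Their variances sum to at most $C\|g\|_\omega^2$, so Bernstein's inequality applies.
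\end{proof}

No smoothness of $g$, $t$ or $\tau$ was used. For $0<N\le n$, let $\delta_N$ be the largest number $2^{-l}$ with $n^2\delta_N^d\le N$. The \emph{$N$-partition} consists of cubes of side $\delta_N$. It has constant $\omega\asymp N$, and for it we write $S_N=S/\omega$. By \eqref{eq:phi}, for every $u>0$,
\begin{equation}\label{eq:bias}
\delta_N^\sigma\le u\,\{Nu^2/\phi(u)\}^{\sigma/d}.
\end{equation}

Suppose that a winner has been declared for each pair in a finite list of candidates, with ties broken by a fixed order. The \emph{tournament estimator} \cite{Bir} is a candidate that minimizes the largest distance to a candidate that beats it, where $\max\emptyset=0$.

\begin{lemma}\label{lem:tour}
If $t_*$ beats every candidate at distance greater than $x$ from it, then the tournament estimator is within distance $x$ of $t_*$.
\end{lemma}
\begin{proof}
The criterion is at most $x$ at $t_*$, hence also at the estimator. If they are different candidates, one of them beats the other.
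\end{proof}

The \emph{basic test} on a partition declares that $t$ beats $t'$ when $S(t-t',(t+t')/2)>0$.

\begin{proposition}\label{prop:basic}
There is a constant $C_1$ such that, if $|t|,|t'|\le1$ and
\[
\|t-t'\|_\omega\ge C_1(\|t-\tau\|_\omega+\|\delta^\sigma\|_\omega),
\]
then $t$ wins the basic test with probability at least $1-2\exp(-c\|t-t'\|_\omega^2)$. Here $c$ depends only on $(d,m,\epsilon_0)$.
\end{proposition}
\begin{proof}
Put $\Delta=t-t'$, so that $\tau-(t+t')/2=\Delta/2+\tau-t$. By Proposition~\ref{prop:score} and the Cauchy--Schwarz inequality, the mean of the score is at least
\[
(\epsilon_0/4)\|\Delta\|_\omega^2-C\|\Delta\|_\omega\big(\|t-\tau\|_\omega+\|\delta^\sigma\|_\omega+n^{-m_0/d}\|\Delta\|_\omega\big)\ge(\epsilon_0/8)\|\Delta\|_\omega^2 .
\]
Apply the tail bound with $\|\Delta\|_\infty\le2$.
\end{proof}

\subsection{General classes of effects}

\begin{theorem}\label{thm:oracle}
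Let $\cN_1,\dots,\cN_J$ be finite sets of measurable functions bounded by one in absolute value. There is an estimator, not depending on $(\alpha,\beta)$, such that for all $\alpha,\beta\in[m_0,m]$, all $\cT$ and all $P\in\cP(\alpha,\beta,\cT)$,
\[
\E_P\|\hat\tau-\tau\|_2^2\lesssim\min_{j\le J}\Big\{\min_{t\in\cN_j}\|t-\tau\|_2^2+\frac{H_j}n+\Big(\frac{H_j}{n^2}\Big)^{4s/(4s+d)}\Big\},\qquad H_j=\log(nJ\,\#\cN_j).
\]
\end{theorem}
\begin{proof}
On the first half-sample, run an $L_2$ tournament on $\cN_j$ with the basic test on the $N$-partition. Do this for each $j$ and each $N\in\{n,n/2,n/4,\dots\}\cap[1/2,n]$.

Fix $j$, let $t_*$ be the member of $\cN_j$ nearest to $\tau$, and put $r=\phi^{-1}(H_j)$. The last two terms in the theorem have sum of order $r^2$, and we may assume $r\le1$. One value of $N$ lies in $(H_j/(2r^2),H_j/r^2]$, and for it $\delta_N^\sigma\le r$ by \eqref{eq:bias}. By Proposition~\ref{prop:basic} and a union bound, with probability at least $1-2/n$, the function $t_*$ beats every member of $\cN_j$ farther than $C(\|t_*-\tau\|_2+r)$ from it. Lemma~\ref{lem:tour} then shows that one of the outputs, say $\tilde t$, has error $\lesssim\|t_*-\tau\|_2+r$.

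On the second half-sample, run a tournament among the at most $nJ$ outputs. Let $H_0=\log(nJ)$. Compare two outputs at distance $D>0$ by the basic test with $N=\min\{n,K_1H_0/D^2\}$, where $K_1$ is a large constant. Suppose one of them is $\tilde t$ and $D\ge C(\|\tilde t-\tau\|_2+r)$, with $C^2$ much larger than $K_1$. Then $\phi(D)\ge C^2H_0$. Hence $ND^2=K_1H_0$ and $\delta_N^\sigma\le(K_1/C^2)^{\sigma/d}D$. By Proposition~\ref{prop:basic}, $\tilde t$ loses with conditional probability at most $2(nJ)^{-2}$. A union bound and Lemma~\ref{lem:tour} finish the proof, since the loss is bounded and $r^2\ge1/n$.
\end{proof}

With singleton sets, Theorem~\ref{thm:oracle} is a validation rule for arbitrary CATE learners trained on separate data. Its remainder is of order $n^{-1}+n^{-8s/(4s+d)}$, up to logarithms. This order cannot be improved even for two constant candidates, by Theorem~\ref{thm:fuzzy} with $\Delta=\varepsilon=c\,\phi^{-1}(1)$.

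When $s$ is known, the partition can follow the local size of $t-t'$. This gives tests with error exponent $I(t-t')$, matching Theorem~\ref{thm:fuzzy}.

\begin{theorem}\label{thm:convex}
If $(\alpha,\beta,\cT)$ is regular and the constant $K$ is sufficiently large, then
\[
\inf_{\hat\tau}\sup_{P\in\cP(\alpha,\beta,\cT)}\E_PI(\hat\tau-\tau)\asymp\cE_n(\cT).
\]
All constants depend on $\cT$ only through $L_0$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:convex}.
\end{proof}

\subsection{$L_p$ risks}

We need one candidate for each requested accuracy, and a test suited to the $L_p$ distance.

\begin{proposition}\label{prop:cand}
Let $1\le p\le\infty$, $\varepsilon\in(0,1]$ and $\bar\gamma\in[m_0/2,m]$. There is an estimator $\hat t\in\cH^{\bar\gamma}(\ell)$ with $|\hat t|\le1$, computed from one half-sample and $(p,\varepsilon,\bar\gamma)$, with the following property. If $\tau\in\cH^{\bar\gamma}(dL)$ and $\varepsilon^{-d/\bar\gamma}\lesssim\phi(\varepsilon)$, then $\E\|\hat t-\tau\|_p^2\lesssim\varepsilon^2$ for $p<\infty$, and $\E\|\hat t-\tau\|_\infty^2\lesssim\ell\varepsilon^2$ for $p=\infty$.
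\end{proposition}
\begin{proof}
See Appendix~\ref{app:cand}.
\end{proof}

Let $|t|,|t'|\le1$, $\Delta=t-t'$ and $D=\|\Delta\|_p>0$. For $p<\infty$ and $k\ge0$, put
\[
u_k=2^{k-1}D,\qquad E_k=\{u_k\le|\Delta|<2u_k\},\qquad g_k=\sgn(\Delta)|\Delta|^{p-1}\mathbf 1_{E_k},
\]
and retain the levels $k$ with $|E_k|u_k^p\ge D^p/\ell^2$. For $p=\infty$, retain the single level $u_0=D/2$, $E_0=\{|\Delta|\ge D/2\}$, $g_0=\sgn(\Delta)\mathbf 1_{E_0}$. The \emph{$L_p$ test} declares that $t$ beats $t'$ when
\[
\sum_{k\text{ retained}}S_{N_k}\Big(g_k,\frac{t+t'}2\Big)>0,\qquad N_k=\min\Big\{n,\frac{\ell^3}{|E_k|u_k^2}\Big\}.
\]
Each level set has its own partition, and none of them depends on $(\alpha,\beta)$.

\begin{proposition}\label{prop:lp}
There is a constant $C_2$ such that the following holds. Assume:
\begin{itemize}
\item[1.] $D\ge n^{-1/2}$ and $D\ge C_2\|t-\tau\|_p$.
\item[2.] $|E_k|\phi(u_k)\ge\ell^4$ for every retained $k$.
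\end{itemize}
Then $t$ wins the $L_p$ test with probability at least $1-e^{-c\ell^2}$.
\end{proposition}
\begin{proof}
There are $O(\ell)$ nonempty levels. Summing over retained levels, put $g=\sum g_k$, $G_k=\int g_k\Delta$ and $G=\sum G_k$. For $p<\infty$, the set $\{|\Delta|<D/2\}$ contributes at most $D^p/2$ to $\int|\Delta|^p$, and the discarded levels contribute $O(D^p/\ell)$. Hence $G\ge D^p/4$ and $\|g\|_{p'}\le D^{p-1}\le4G/D$, where $p'$ is the conjugate exponent. The bound $\|g\|_{p'}\le4G/D$ is immediate for $p=\infty$.

Condition 2 and $\phi(u)\le nu^2$ give $N_k|E_k|u_k^2=\ell^3$. By \eqref{eq:bias}, $\delta_{N_k}^\sigma\le\ell^{-\sigma/d}u_k$. Since $u_k\|g_k\|_1\le G_k$, the terms $b_1$ in Proposition~\ref{prop:score} contribute $O(\ell^{-\sigma/d}G)$ to the mean of the statistic. Averaging over cubes is an $L_p$ contraction, so by H\"older's inequality the terms $b_2$ contribute $O(\ell n^{-m_0/d}G)$. The main term is
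\[
\int gv(\Delta/2+\tau-t)\ge(\epsilon_0/4-1/C_2)G .
\]
The mean is thus at least $\epsilon_0G/8$ for large $C_2$. On $E_k$, the function $|g_k|$ is constant up to a bounded factor. The tail bound therefore shows that the $k$th summand deviates from its mean by $\ell^{-1/2}G_k$ or more with probability at most $2\exp(-cN_k|E_k|u_k^2/\ell)=2e^{-c\ell^2}$. Take a union bound over $k$.
\end{proof}

\subsection{Main results and discussion}

\begin{theorem}\label{thm:main}
Let $1\le p\le\infty$ and $\Theta\subset[m_0,m]^2$. A function $a:\Theta\to[0,\infty)$ is attainable in $L_p$ if and only if \eqref{C1} and \eqref{C2} hold. In that case one estimator satisfies, uniformly over $\theta\in\Theta$,
\[
\sup_{P\in\cP_\theta}\E_P\|\hat\tau-\tau\|_p^2\lesssim(\log n)^{C}\,n^{-2a(\theta)} .
\]
The logarithmic factor can be omitted if $p<\infty$ and \eqref{C2} holds with a positive margin that is uniform over $\Theta\times\Theta$. The functions attainable at a fixed point are the same as those attainable in $L_\infty$.
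\end{theorem}

\begin{proof}
Necessity is Theorem~\ref{thm:lower}. This includes the pointwise case, because for $p=\infty$ condition \eqref{C1} is \eqref{C2} with $\theta=\theta'$. We prove sufficiency.

\emph{The estimator.} Give $\theta=(s,\gamma)$ the label
\[
(\varepsilon_\theta,\gamma_\theta)=\big(e^{-\lfloor a(\theta)\ell\rfloor},\ \lfloor\gamma\ell\rfloor/\ell\big).
\]
Then $n^{-1/2}\le n^{-a(\theta)}\le\varepsilon_\theta\le en^{-a(\theta)}$, and there are $O(\ell^2)$ labels. For each label, compute the candidate $t_\theta$ of Proposition~\ref{prop:cand} from the first half-sample. Let $\Lambda\ge1$ be as chosen below. Compare $t_\theta$ and $t_{\theta'}$ by the $L_p$ test on the second half-sample if
\begin{equation}\label{eq:far}
D=\|t_\theta-t_{\theta'}\|_p\ge\Lambda\max(\varepsilon_\theta,\varepsilon_{\theta'}).
\end{equation}
Otherwise the candidate with the smaller $\varepsilon$ wins. Let $\hat\tau$ be the tournament estimator for the $L_p$ distance.

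Fix $P\in\cP_\theta$, and let $\phi$ refer to its index $s$. By \eqref{C1} and \eqref{eq:scale}, $\phi(\varepsilon_\theta)\ge\varepsilon_\theta^{-d/\gamma}\asymp\varepsilon_\theta^{-d/\gamma_\theta}$. Thus Proposition~\ref{prop:cand} applies to $t_\theta$. Condition on the first half-sample, and suppose that \eqref{eq:far} holds for some $\theta'$. We verify Condition 2 of Proposition~\ref{prop:lp}.

\emph{The height of the difference.} Put $\gamma_0=\min(\gamma,\gamma')$, $\bar\gamma=\min(\gamma_\theta,\gamma_{\theta'})$, $\Delta=t_\theta-t_{\theta'}\in\cH^{\bar\gamma}(2d\ell)$ and $U=\|\Delta\|_\infty\in[n^{-1/2},2]$. Take a cube in $[0,1]^d$ of side $h=\{U/(2d\ell)\}^{1/\bar\gamma}$ containing a maximizer $x$ of $|\Delta|$. The Taylor polynomial of $\Delta$ at $x$ is $O(U)$ on this cube, so its coefficients in the variable $(y-x)/h$ are $O(U)$. Hence $|\Delta(y)|\ge U/2$ for $|y-x|\le ch$. Since $U^{d/\bar\gamma}\asymp U^{d/\gamma_0}$,
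\begin{equation}\label{eq:vol}
|\{|\Delta|\ge U/2\}|\ge\ell^{-C}U^{d/\gamma_0}.
\end{equation}
Define $w$ by $w^{1+d/(p\gamma_0)}=D$. For $p<\infty$, \eqref{eq:vol} gives $U\le\ell^Cw$. A retained level therefore has $u_k\in[D/2,\ell^Cw]$ and $|E_k|\phi(u_k)\ge\ell^{-2}D^pu_k^{-p}\phi(u_k)$. The function $u^{-p}\phi(u)$ is the minimum of two monotone functions, so its minimum over this interval is at an endpoint. Thus
\begin{equation}\label{eq:end}
|E_k|\phi(u_k)\ge\ell^{-C}\min\{\phi(D),\ w^{d/\gamma_0}\phi(w)\}.
\end{equation}
For $p=\infty$ we have $w=D=U$, and \eqref{eq:end} follows directly from \eqref{eq:vol}.

\emph{Use of the two conditions.} By \eqref{C1}, $\phi(D)\ge n^{d\rho(s,\gamma)/\gamma}$, which is at least a fixed positive power of $n$. For the other term we have, with $\iota=0$,
\[
\min\{a(\theta),a(\theta')\}\le\Big(1+\frac d{p\gamma_0}\Big)\rho(s,\gamma_0)-\iota .
\]
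This follows from \eqref{C1} if $\gamma_0=\gamma$, and from \eqref{C2} with $\theta$ and $\theta'$ exchanged if $\gamma_0=\gamma'$. If $p<\infty$ and \eqref{C2} has a uniform margin, both cases allow a fixed $\iota>0$. By \eqref{eq:far}, $w\ge(\Lambda n^\iota)^{c}n^{-\rho(s,\gamma_0)}$ with $c=(1+d/m_0)^{-1}$. So \eqref{eq:scale} gives $w^{d/\gamma_0}\phi(w)\ge(\Lambda n^\iota)^{2c}$. Take $\Lambda=1$ if $\iota>0$, and otherwise take $\Lambda$ to be a large fixed power of $\ell$. The right side of \eqref{eq:end} then exceeds $\ell^4$.

\emph{Conclusion.} Consider a candidate $t_{\theta'}$ farther than $\max\{\Lambda\varepsilon_\theta,C_2\|t_\theta-\tau\|_p\}$ from $t_\theta$. If \eqref{eq:far} fails, then $\varepsilon_{\theta'}>\varepsilon_\theta$ and $t_\theta$ wins. If it holds, Proposition~\ref{prop:lp} applies. By Lemma~\ref{lem:tour}, outside an event of probability $O(\ell^2e^{-c\ell^2})$,
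\[
\|\hat\tau-\tau\|_p\le\Lambda\varepsilon_\theta+(1+C_2)\|t_\theta-\tau\|_p .
\]
The loss is bounded, so Proposition~\ref{prop:cand} gives the stated risk.
\end{proof}

\begin{corollary}\label{cor:four}
\begin{itemize}
\item[(1.)] For any $m_0$ and $m$, one estimator satisfies
\[
\sup_{P\in\cP(\alpha,\beta,\cH^\gamma(L))}\E_P\|\hat\tau-\tau\|_p^2\lesssim n^{-2\rho(s,\gamma)}
\]
for all $1\le p\le4$ and all $\alpha,\beta,\gamma\in[m_0,m]$. For fixed $4<p<\infty$, one estimator satisfies this bound for all such indices with $p_s\ge p$.
\item[(2.)] Let $4<p\le\infty$, and let $s'$ be any number with $4<p_{s'}<p$. There are $\theta$ and $\theta'=(s',\gamma')$ such that $\rho$ is not attainable in $L_p$ on $\{\theta,\theta'\}$. Every estimator loses a fixed power of $n$ on one of these two classes.
\end{itemize}
\end{corollary}
\begin{proof}
(1.) It suffices to treat $p\ge4$. The index sets are compact, so we need only show that \eqref{C2} is strict for $a=\rho$. If $\rho(s',\gamma)=\gamma/(2\gamma+d)$, its right side exceeds $\rho(s,\gamma)$. Otherwise $p_{s'}>4$ by \eqref{eq:low}, so $p\le p_{s'}$ in both assertions. The right side is then
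\begin{equation}\label{eq:ratio}
\frac2{p_{s'}}\cdot\frac{1+d/(p\gamma)}{1+d/(p_{s'}\gamma)},
\end{equation}
which is at least $2/p_{s'}>\rho(s',\gamma')$.

(2.) Take $s=d/4$, and $\gamma$ so large that $\rho(s,\gamma)=\gamma/(2\gamma+d)>2/p_{s'}$. The right side of \eqref{C2} is at most \eqref{eq:ratio}, which is now less than $2/p_{s'}$. Since $\rho(s',\gamma')\to2/p_{s'}$ as $\gamma'\to\infty$, condition \eqref{C2} fails for large $\gamma'$. Choose $[m_0,m]$ to contain these indices and apply Theorem~\ref{thm:lower}.
\end{proof}

For example, let $d=8$, $\theta=(2,2)$ and $\theta'=(1/2,4)$. Each class has minimax exponent $1/6$. Their union has exponent $1/6$ in $L_p$ for $p\le24$, but only $1/7$ under uniform or pointwise loss. More generally, for $p=\infty$, condition \eqref{C2} says that each nonempty set $\{a\ge y\}$ lies in a quadrant $\{s\ge s_y,\gamma\ge\gamma_y\}$ with $\rho(s_y,\gamma_y)\ge y$. One can therefore adapt along a single monotone path of smoothness levels, chosen in advance, and no further.

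We next record the $L_2$ rates for general classes.

\begin{corollary}\label{cor:entropy}
Let $\cT$ be a class bounded by one, with finite $L_2$ metric entropy $H(\cdot)$. Let $r=r_n$ satisfy $H(r)+\log n\lesssim\phi(r)$. An estimator that does not depend on $(\alpha,\beta)$ has squared $L_2$ risk $\lesssim r^2$ on $\cP(\alpha,\beta,\cT)$. This is the minimax order if $(\alpha,\beta,\cT)$ is regular and $\cT$ contains at least $e^{c\phi(r)}$ functions whose pairwise distances are $\gtrsim r$ in $L_2$ and $\lesssim r$ in $L_{p_s}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:oracle} to minimal nets of $\cT$ with radii $2^{-j}\in[1/n,2]$. For the lower bound, repeat the proof of Theorem~\ref{thm:lowerconvex} with the given packing, centered at one of its members, and use $I(g)\le\phi(\|g\|_{p_s})$.
\end{proof}

As an illustration, consider a kernel ball $\{\sum b_k\psi_k:\sum k^{2/w}b_k^2\le c\}$ with uniformly bounded orthonormal $\psi_k$, and assume regularity. Its entropy is of order $r^{-w}$. Random signs on the first $r^{-w}$ coordinates give the required packing, by Khintchine's inequality. The minimax exponent is thus $\min\{1/(2+w),\,1/(1+d/(4s)+w/2)\}$. The regression rate is attainable exactly when $s\ge d/(4+2w)$.

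Finally, we discuss an estimated density. The lower bounds remain valid when $f$ is unknown. For the upper bounds, suppose a separate sample provides $\hat f\ge f_-$ with $\zeta=\|f/\hat f-1\|_\infty=o(1/\ell)$. Suppose it also provides $\hat\pi$ and $\hat\mu_0$ with $\hat\pi-\pi\in\cH^\alpha(L)$ and $\hat\mu_0-\mu_0\in\cH^\beta(L)$; the choice $\hat\pi=\hat\mu_0=0$ is allowed. Thin with $\hat f$, redefine $Y_t=Y-\hat\mu_0(X)-At(X)$, and replace the displayed factors $A,A'$ in $\Xi_Q$ by $A-\hat\pi(X)$ and $A'-\hat\pi(X')$.

The probability and the covariate density of each pair then change by factors $1+O(\zeta)$. Given $(X,X')$, every term in the mean of $\Xi_Q$ other than $gv(\tau-t)$ contains one factor $\pi-\hat\pi$ and one factor $\mu_0-\hat\mu_0+\pi(\tau-t)$. So Proposition~\ref{prop:score} holds with $n^{-m_0/d}+\zeta$ in place of $n^{-m_0/d}$, and with $\zeta\|\hat\pi-\pi\|_\infty\|\hat\mu_0-\mu_0\|_\infty$ added to the bound on $b_1$. The tests remain valid at distances above a constant multiple of this product. Conditionally on the separate sample, the upper bounds in Theorems~\ref{thm:oracle} and~\ref{thm:main} therefore hold with its square added. This is a sup-norm version of the third-order remainder in \cite{KBRW,LN}.

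\section{Conclusion}

We have determined which convergence exponents a single CATE estimator can attain under every $L_p$ loss. The integrated and uniform risks have the same minimax exponent, yet they behave very differently when the smoothness is unknown: adaptation is free up to $L_4$ and has a polynomial price beyond it. The same information functional that explains this threshold extends the minimax theory to general convex classes of effects.

Several questions remain. We have not identified the exact logarithmic factors for $p=\infty$ or when \eqref{C2} is an equality. Our characterization concerns exponents that depend on $(\alpha,\beta)$ through $s$, as the minimax exponent does. Our estimators search over nets and are not designed for fast computation. Adaptation under an unknown rough density, where the minimax exponent itself changes \cite{HL}, is not covered.

\appendix
\section{Proofs for Lower Bound}

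\subsection{A local scale function}

For $\Delta\in\cH^\sigma(1)$ and $\varepsilon\in(0,1]$, define
\[
R(x)=\max\Big\{\varepsilon^{1/\sigma},\ \max_{|k|<\sigma}|\partial^k\Delta(x)|^{1/(\sigma-|k|)}\Big\}\le1,
\]
where $k$ is a multi-index of order $|k|$. Note that $|\Delta|\le R^\sigma$.

\begin{lemma}\label{lem:scale}
There is $c_1\in(0,1/2)$ such that, with $O_x=\{y\in[0,1]^d:|y-x|\le c_1R(x)\}$:
\begin{itemize}
\item[(1.)] $R(x)/2\le R(y)\le2R(x)$ for $y\in O_x$.
\item[(2.)] Either $R(x)^\sigma=\varepsilon$ or $R(x)^\sigma\lesssim\av_{O_x}|\Delta|$.
\item[(3.)] $\int\psi(R^\sigma)\lesssim\psi(\varepsilon)+\int\psi(|\Delta|)$ for every $\psi(y)=\min(\kappa_1y^2,\kappa_2y^{p_s})$ with $\kappa_1,\kappa_2>0$.
\end{itemize}
All constants depend only on $(\sigma,d)$.
\end{lemma}
\begin{proof}
Let $j=\lceil\sigma\rceil-1$. For $y\in O_x$ and $|k|\le j$, Taylor's theorem gives
\[
|\partial^k\Delta(y)-\partial^k\Delta(x)|\le Cc_1^{\sigma-j}R(x)^{\sigma-|k|}.
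\]
This proves (1.) for small $c_1$.

If $R(x)^\sigma>\varepsilon$, then $|\partial^k\Delta(x)|=R(x)^{\sigma-|k|}$ for some $k$. Take a cube in $O_x$ with vertex $x$ and side $c'R(x)$. By equivalence of norms on polynomials, the Taylor polynomial at $x$ has mean absolute value at least $c(c')^jR(x)^\sigma$ on this cube. The remainder is at most $C(c')^\sigma R(x)^\sigma$. A small fixed $c'$ gives (2.).

For (3.), let $\bar u=\av_{O_x}|\Delta|$. Values $|\Delta|\ge\bar u/2$ account for at least half of this average, and $\psi(y)/y$ is increasing. Hence $\av_{O_x}\psi(|\Delta|)\ge\psi(\bar u/2)$. By (2.), $\psi(R(x)^\sigma)\lesssim\psi(\varepsilon)+\av_{O_x}\psi(|\Delta|)$. Integrate over $x$, using that (1.) implies $\int|O_x|^{-1}\mathbf 1\{y\in O_x\}\,dx\lesssim1$ for every $y$.
\end{proof}

For real $b$, write $g\in\cS^b$ if the functions $y\mapsto R(x)^{-b}g(x+R(x)y)$, on the boxes $(O_x-x)/R(x)$, have $\sigma$-H\"older norms bounded by a constant depending only on $(\alpha,\beta,d)$. Then $\Delta\in\cS^\sigma$, and the product rule gives $\cS^b\cS^{b'}\subset\cS^{b+b'}$. Moreover,
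\begin{equation}\label{eq:embed}
\cS^b\subset\cH^b(C)\qquad(0<b\le\sigma).
\end{equation}
To see this, note first that the derivatives of order less than $b$ are bounded because $R\le1$. Let $|k|=\lceil b\rceil-1$ and $R(y)\le R(x)$. If $y\in O_x$, the H\"older bound for $\partial^kg$ follows by rescaling. Otherwise $|\partial^kg(x)|+|\partial^kg(y)|\lesssim R(x)^{b-|k|}\lesssim|x-y|^{b-|k|}$.

\subsection{Proof for Theorem~\ref{thm:fuzzy}}\label{app:fuzzy}

\paragraph{The bumps.}
Let $B$ be smooth and supported in $[-1,1]^d$, with $\sum_{j\in\mathbb Z^d}B(x-j)^2=1$. For $i=(l,j)$, put
\[
\delta_i=2^{-l},\qquad B_i(x)=B(2^lx-j),\qquad \Omega_i=\{x\in[0,1]^d:|2^lx-j|\le1\}.
\]
Let $\bar R$ be the supremum of $R(x)$ over $x$ and $\Delta\in\mathcal D$. We use the finitely many indices with $\Omega_i\ne\emptyset$ and $c_1\varepsilon^{1/\sigma}/4<\delta_i\le\bar R$. Attach independent uniform signs $\lambda_i$ to them. Put $\nu=\min(\alpha,\beta)$ and $\delta_*=c_*n^{-1/d}$, where $c_*\le1$ is a small constant.

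Given $\Delta$, classify the indices as follows.
\begin{itemize}
\item $i$ is \emph{fine} if $\delta_i\le c_1R(x)/2$ for some $x\in\Omega_i$, and \emph{coarse} otherwise.
\item $i$ is \emph{matched} if $c_1R(x)/4<\delta_i\le c_1R(x)/2$ for some $x\in\Omega_i$.
\item $i$ is \emph{hidden} if it is fine and $\delta_i\le\delta_*$, and \emph{revealed} otherwise.
\end{itemize}
If $i$ is fine, then $\Omega_i\subset O_x$ for the corresponding $x$. By Lemma~\ref{lem:scale}, $R$ then varies by a factor of at most $4$ on $\Omega_i$, and $\delta_i\le c_1R$ there. If $i$ is matched, then $\delta_i\asymp R$ on $\Omega_i$. So only boundedly many matched sets $\Omega_i$ meet any $O_x$, and any signed sum of terms $\delta_i^bB_i$ over matched indices lies in $\cS^b$. For each $x$ there is a level at which all indices with $x\in\Omega_i$ are matched. Hence
\[
V=\sum_{i\text{ matched}}\delta_i^\sigma B_i^2
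\]
satisfies $V\in\cS^\sigma$ and $V\gtrsim R^\sigma$, and therefore $1/V\in\cS^{-\sigma}$.

\paragraph{The hypotheses.}
For a small constant $\eta$, let $c_0=\eta^2$, $\tau=\tau_0+\eta^2\Delta$ and $u=\eta\sum_i\lambda_i\delta_i^\nu B_i$. If $\alpha\ne\beta$, this sum runs over all indices and does not depend on $\Delta$. If $\alpha=\beta$, it runs only over the matched hidden indices. Let $u_h$, $u_r$ and $u_c$ be its hidden, revealed and coarse parts. Define
\[
z=-\eta\,\frac{\Delta\,(1-\mathbf 1\{\alpha<\beta\}u_c^2)}{V}\sum_{i\text{ matched and hidden}}\lambda_i\delta_i^{\sigma-\nu}B_i .
\]

We claim that $u\in\cH^\nu(C\eta)$. For $\alpha=\beta$ this follows from \eqref{eq:embed}. In general, level $l$ has $k$th derivatives of size $O(\eta2^{-l(\nu-|k|)})$. If $\nu$ is not an integer, splitting the sum at $2^{-l}\asymp|x-y|$ gives two geometric series and proves the claim. If $\|\Delta\|_\infty\le\varepsilon$ on $\mathcal D$, then $\bar R^\sigma\lesssim\varepsilon$ by Lemma~\ref{lem:scale}, and the claim holds because there are only boundedly many levels.

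A coarse set $\Omega_i$ that meets $O_x$ has $\delta_i\gtrsim R(x)$. Since $\sum_l2^{-l\nu}<\infty$, this gives $u_c/\eta\in\cS^0$. Thus $z/\eta\in\cS^{\sigma-\nu}$ and $\Delta u_c\in\cS^\sigma$. By \eqref{eq:embed}, $z\in\cH^{\max(\alpha,\beta)}(C\eta)$ and $\Delta u_c\in\cH^\sigma(C)$.

Take $Y$ binary, and put $T=2A-1$ and $W=2Y-1$. To a triple $(g_1,g_2,t)$ associate the conditional probabilities $F/4$ of $(A,Y)$ given $X$, where
\[
F(g_1,g_2,t)=(1+Tg_1)\{1+W(\tau_0+g_2+Tt)\}.
\]
This law has $\pi=(1+g_1)/2$, $\mu_0=(1+g_2+\tau_0-t)/2$ and effect $t$. We use the following triples.
\[
\begin{array}{c|c|c}
&\text{baseline}&\text{alternative}\\\hline
\alpha=\beta&(0,0,\tau_0)&(z,u,\tau)\\
\alpha>\beta&(0,u,\tau_0)&(z,u,\tau)\\
\alpha<\beta&(u,0,\tau_0)&(u,\ z-\eta^2\Delta u_c,\ \tau)
\end{array}
\]
For small $\eta$, all the functions $F$ are bounded above and away from zero, and every alternative lies in $\cP(\alpha,\beta,\{\tau\})$. Let $\bar P$ and $\bar Q_\Delta$ be the mixtures of the $n$-fold products over the signs. The law $\bar P$ does not depend on $\Delta$.

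\paragraph{One observation.}
Condition on the covariates and the revealed signs. These have the same law under both mixtures, so it suffices to bound the expected conditional divergence. Write $\E_h$ for the average over hidden signs. The baseline and the alternative have the forms
\[
F^\circ+\xi\qquad\text{and}\qquad F^\circ+\xi+\chi+e,
\]
where $F^\circ$ is free of hidden signs, and $\xi$ and $\chi$ are linear in them. For $\alpha>\beta$,
\[
\chi=Tz\{1+W(\tau_0+u_r+T\tau)\},\qquad e=TW(\eta^2\Delta+u_hz).
\]
For $\alpha=\beta$ the same formulas hold with $Wu_h$ added to $\chi$. For $\alpha<\beta$,
\[
\chi=Wz(1+Tu_r),\qquad e=W\eta^2\Delta(u-u_c)+TW\{\eta^2\Delta(1-uu_c)+u_hz\}.
\]
Hidden bumps at $x$ have $\delta_i\le c_1R(x)$, so $|u_h|\lesssim R^\nu$. In every case,
\begin{equation}\label{eq:sizes}
|\xi|\lesssim R^\nu,\qquad|\chi|\lesssim R^{\sigma-\nu},\qquad|e|\lesssim R^\sigma,
\end{equation}
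with constants independent of $c_*$.

If $c_1R(x)\le\delta_*$, all fine bumps at $x$ are hidden. At such a point $u_r=u_c$ and $\E_h(u_hz)=-\eta^2\Delta(1-\mathbf 1\{\alpha<\beta\}u_c^2)$. It follows that $\E_he=0$, so the two laws of a single observation at $x$ agree. At other points their divergence is $O(R^{2\sigma})$.

\paragraph{The whole sample.}
Join two observations if their covariates lie in a common hidden $\Omega_i$. Different connected components involve disjoint sets of hidden signs, so the conditional divergence is a sum over components. Isolated observations contribute, in expectation,
\[
\lesssim n\int_{\{c_1R>\delta_*\}}R^{2\sigma}\lesssim c_*^{-d}\int\phi(R^\sigma).
\]

Consider a component of size $k\ge2$ containing the covariate value $x$. On it $R\le4^kR(x)$. Expand
\[
\E_h\prod(F^\circ+\xi+\chi+e)-\E_h\prod(F^\circ+\xi),
\]
where the products run over the component. Every term that does not cancel contains a factor $\chi$ or $e$. A term with one $\chi$ and otherwise only factors $F^\circ$ has mean zero. Every other term contains $e$, or two factors $\chi$, or both $\chi$ and $\xi$. Since $2(\sigma-\nu)\ge\sigma$, \eqref{eq:sizes} bounds the difference by $C^kR(x)^\sigma$. The baseline product is at least $c^k$. The $\chi^2$-divergence of the component, and hence its Kullback--Leibler divergence, is therefore at most $C^kR(x)^{2\sigma}$.

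Each component has a spanning tree, and there are $\binom nkk^{k-2}\le(3n)^k$ labelled trees on $k$ observations. Root each tree at its smallest label. Two joined covariates $x,y$ satisfy $|x-y|\le2\min\{R(x),\delta_*\}$. Use this bound for one edge at the root and the bound $2\delta_*$ for the other edges. Integrating from the leaves, the expected contribution of all components with $k\ge2$ is at most
\[
\sum_{k\ge2}C^k(n\delta_*^d)^{k-2}\int n^2R^{2\sigma}\min(R,\delta_*)^d\le\sum_{k\ge2}C^kc_*^{d(k-2)}\int\phi(R^\sigma).
\]
Fix $c_*$ so that the series converges. Lemma~\ref{lem:scale} now gives $\KL(\bar Q_\Delta,\bar P)\lesssim I(\Delta)+\phi(\varepsilon)$. \qed

\section{Proofs for Upper Bound}

\subsection{Proof for Theorem~\ref{thm:convex}}\label{app:convex}

The lower bound is Theorem~\ref{thm:lowerconvex}. For the upper bound we first construct a test between distinct $t,t'\in\cT$. Put $\Delta=t-t'$ and $\psi(u)=\min\{nu^2,\kappa^dn^2u^{p_s}\}$, where $\kappa\le c_1$ is a small constant. Let $R$ be the scale function of $\Delta/(2L_0)$, with $\varepsilon$ so small that $\psi(\varepsilon)\le\int\psi(|\Delta|)$.

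Use the basic test on the partition into maximal dyadic cubes $Q$ of side at most $\min\{n^{-1/d},\kappa\sup_QR\}$. By maximality and Lemma~\ref{lem:scale},
\[
\delta\asymp\min(n^{-1/d},\kappa R),\qquad\omega\asymp\psi(R^\sigma)/R^{2\sigma}.
\]
Here and in the next two displays the constants do not depend on $\kappa$. Since $|\Delta|\lesssim R^\sigma$ and $\psi(u)/u^2$ is nondecreasing, Lemma~\ref{lem:scale} gives
\[
\|\Delta\|_\omega^2\gtrsim\int\psi(|\Delta|)\gtrsim\int\psi(R^\sigma)\asymp\|R^\sigma\|_\omega^2 .
\]
In particular, $\|\delta^\sigma\|_\omega\lesssim\kappa^\sigma\|\Delta\|_\omega$ and $\|\Delta\|_\omega^2\gtrsim\kappa^dI(\Delta)$. For $y\in(0,1)$, splitting according to whether $|t-\tau|\le yR^\sigma$ gives
\[
\|t-\tau\|_\omega^2\lesssim y^2\|\Delta\|_\omega^2+y^{-d/\sigma}I(t-\tau).
\]
Fix $\kappa$ and $y$ small. By Proposition~\ref{prop:basic}, there are constants $C_3,c_3$ such that
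\begin{equation}\label{eq:test}
d_n(t,t')\ge C_3d_n(t,\tau)\quad\Longrightarrow\quad\Pr(t\text{ loses to }t')\le2e^{-c_3I(t-t')} .
\end{equation}

Let $r^{p_s}=\cE_n(\cT)+1$. Run a $d_n$-tournament on a maximal $r$-separated subset $\cN$ of $\cT$, which is finite. Let $t_*\in\cN$ be within $r$ of $\tau$. For $x>Kr$, a ball of radius $x$ in $\cT$ is covered by at most $M(x/K)\le\exp\{(x/K)^{p_s}\}$ balls of radius $x/K$ centered in $\cT$. Iterate until the radius is at most $Kr$. Each resulting ball contains at most $M(r)\le\exp(r^{p_s})$ points of $\cN$. So for $x\ge Kr$, at most $\exp\{3(x/K)^{p_s}\}$ points of $\cN$ lie within $x$ of $t_*$. For large $K\ge C_3$, \eqref{eq:test} and Lemma~\ref{lem:tour} yield
\[
\Pr\{d_n(\hat\tau,t_*)>x\}\le\sum_{j\ge0}2\exp\{3(2^{j+1}x/K)^{p_s}-c_3(2^jx)^{p_s}\}\lesssim e^{-c_3x^{p_s}/2}\qquad(x\ge Kr).
\]
Integration gives $\E I(\hat\tau-\tau)\lesssim\cE_n(\cT)+1$.

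It remains to remove the added constant. Let $D>0$ be the $d_n$-diameter of $\cT$; the case $D=0$ is trivial. The risk is at most $D^{p_s}$. By convexity, $\cT$ contains two points at distance $r_0=\min(D,1)/2$. As $r_0^{p_s}\le\log2$, we have $\cE_n(\cT)\ge r_0^{p_s}$. Hence $\min\{\cE_n(\cT)+1,D^{p_s}\}\lesssim\cE_n(\cT)$. \qed

\subsection{Proof for Proposition~\ref{prop:cand}}\label{app:cand}

Let $h$ be the largest number $2^{-l}\le\varepsilon^{1/\bar\gamma}$, and let $N=\min(n,\varepsilon^{-2}h^{-d})$. The assumption gives $h^{-d}\lesssim\phi(\varepsilon)\le n\varepsilon^2$. Hence $Nh^d\asymp\varepsilon^{-2}$ and $h\gtrsim n^{-1/(2\bar\gamma+d)}$, so $\delta_N\le h$. By \eqref{eq:bias}, $\delta_N^\sigma\lesssim\varepsilon$.

Fix a dyadic cube $E$ of side $h$. Let $g_1,\dots,g_q$ be a basis of the polynomials of degree at most $m$, orthonormal for the uniform law on $E$ and extended by zero. These functions are uniformly bounded. For $b\in\mathbb R^q$, put $t_b=\sum b_jg_j$ and
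\[
\Psi(b)=\big(h^{-d}S_N(g_i,t_b)\big)_{i\le q}=\Psi(0)-\hat Gb .
\]
Let $\hat b=\hat G^{-1}\Psi(0)$, or $\hat b=0$ if $\hat G$ is singular. On $E$, let $\tilde t$ be $t_{\hat b}$ truncated to $[-1,1]$.

For any fixed bounded $b$, Proposition~\ref{prop:score} gives
\[
\Pr\{|\Psi(b)-\E\Psi(b)|>y\}\le Ce^{-cy^2/\varepsilon^2}\qquad(0<y\le1).
\]
Applied at zero and at the unit vectors, it also gives $\E\hat G=(\av_E\,vg_ig_j)_{i,j}+o(1)$. Since $v\ge\epsilon_0/2$, we have $\|\hat G^{-1}\|\lesssim1$ outside an event of probability $Ce^{-c/\varepsilon^2}$.

Let $t_{b^*}$ be a Taylor polynomial of $\tau$ on $E$, so that $|\tau-t_{b^*}|\lesssim h^{\bar\gamma}\le\varepsilon$ there. Then $|\E\Psi(b^*)|\lesssim\varepsilon$ and $\hat b-b^*=\hat G^{-1}\Psi(b^*)$. Therefore
\[
\Pr\Big\{\sup_E|\tilde t-\tau|>C\varepsilon(1+y)\Big\}\le Ce^{-cy^2}
\]
for $0<y\le1/\varepsilon$. The bound also holds for larger $y$, because $|\tilde t-\tau|\le2$. Integrating this tail gives the claimed risk bound for $\tilde t$ when $p<\infty$. A union bound over the $h^{-d}\le n$ cubes gives it when $p=\infty$.

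Finally, fix a finite $n^{-1}$-net, in the supremum norm, of $\{t\in\cH^{\bar\gamma}(\ell):|t|\le1\}$. Let $\hat t$ be the element of the net nearest to $\tilde t$ in $L_p$. The class contains $\tau$ once $\ell\ge dL$, so $\|\hat t-\tau\|_p\le2\|\tilde t-\tau\|_p+n^{-1}$. \qed

\end{document}
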